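\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cJ}{\mathcal J}
\newcommand{\An}{\mathfrak A}
\newcommand{\sR}{\mathsf R}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\iu}{\mathtt i}
\newcommand{\unit}{\mathbf 1}
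\newcommand{\frt}{\mathfrak t}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}

\title[Threefolds with Del Pezzo Divisors and Modular Forms]{Gromov--Witten Classes of Threefolds\\ with Del Pezzo Divisors and Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a smooth projective threefold in which some del Pezzo surfaces can be contracted crepantly. We prove that its Gromov--Witten classes, summed over the contracted curve classes, are quasi-modular and satisfy a holomorphic anomaly equation. This holds in every genus and degree, in the cohomology of $\Mbar_{g,n}$. We also prove the Crepant Resolution Conjecture in all genera for every projective threefold whose singularities are of type $\frac13(1,1,1)$. The threefolds need not be toric or have semisimple quantum cohomology; compact Calabi--Yau threefolds are included.
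\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective threefold, and let $S_1,\dots,S_N\subset X$ be disjoint smooth del Pezzo surfaces on which $K_X$ is trivial. We assume that some ample class $H$ satisfies $H|_{S_i}=a_ic_1(S_i)$ with $a_i\in\Z$. This is automatic if the $S_i$ are planes, and it holds whenever a morphism to a projective variety contracts the $S_i$ to points and is an isomorphism elsewhere. The class $L=H+\sum a_iS_i$ is zero on the $S_i$ and positive on all other curves. Set
\begin{equation}\label{eq:Omega}
\Omega^X_{g,d}(x_1,\dots,x_n)=\sum_{L\cdot\beta=d} m^\beta e^{\sum_i t_iS_i\cdot\beta}\,
p_*\Big(\prod_j\ev_j^*x_j\cap[\Mbar_{g,n}(X,\beta)]^\vir\Big),
\end{equation}
where $p$ is the map to $\Mbar_{g,n}$ and the $m^\beta$ are Novikov monomials. The sum is infinite, because curves in the $S_i$ have $L$-degree zero.

For a del Pezzo surface $S$ put $c=c_1(S)$ and $\chi=12-c^2$. The local Gromov--Witten invariants $N_{g,\beta}$ of $K_S$ define potentials
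\[
F^g=\frac{c^2}{6}\,t^3\,\delta_{g,0}+\frac{c^2-\chi}{24}\,t\,\delta_{g,1}+\sum_{\beta\ne0}N_{g,\beta}Q^\beta,
\qquad Q^\beta=m^\beta e^{-t\,c\cdot\beta}.
\]
In \S\ref{sec:surface} we write down a mirror map $t=t(u)$ and a polynomial $\Delta(u)$ in terms of the quantum cohomology of $S$. Define $\varpi$ and $\tau$ by
\begin{equation}\label{eq:tau}
\varpi=\frac{dt}{du},\qquad e^{2\pi\iu\tau}=(-1)^{c^2}m^c\exp\Big(-\frac{\partial^2F^0}{\partial t^2}\Big).
\end{equation}
A subscript $i$ marks the quantities attached to $S_i$. Our first result is:

\begin{maintheorem}[see Theorems~\ref{thm:curve} and~\ref{thm:global}]\label{thm:A}
For each del Pezzo surface $S$ there are monic polynomials $f_2,f_4,f_6\in\Q[H_2(S;\Z)][u]$, of degrees $2,4,6$, with the following properties.
\begin{itemize}
\item[(1)] The curve $y^2=4x^3-\frac1{12}f_4(u)x-\frac1{216}f_6(u)$ is smooth exactly when $\Delta(u)\neq0$, and its period lattice is $2\pi\varpi(\Z+\tau\Z)$.
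\item[(2)] \emph{(Quasi-modularity)} For every $X$ as above, all $g,n,d$, and all admissible insertions $x_j$ (\S\ref{sec:admissible}), the series $\Omega^X_{g,d}(x_1,\dots,x_n)$ is a polynomial, with coefficients in $H^*(\Mbar_{g,n};\Q)$, in $m^\beta$, $u_i$, $\Delta_i^{-1}$ and
\[
\kappa_i=\frac1{12}\Big(\frac{E_2(\tau_i)}{\varpi_i^2}-f_{2,i}(u_i)\Big).
\]
\item[(3)] \emph{(Holomorphic anomaly equation)} With $\mathsf s_i=\varpi_iS_i$ and $\iota$ the gluing maps,
\[
\frac{\partial}{\partial\kappa_i}\Omega^X_{g,d}(x)=\frac12\iota_*\Omega^X_{g-1,d}(x,\mathsf s_i,\mathsf s_i)
+\frac12\sum_{\substack{g_1+g_2=g,\ d_1+d_2=d\\ I\sqcup J=\{1,\dots,n\}}}
\iota_*\big(\Omega^X_{g_1,d_1}(x_I,\mathsf s_i)\otimes\Omega^X_{g_2,d_2}(x_J,\mathsf s_i)\big).
\]
\end{itemize}
\end{maintheorem}

Thus each series \eqref{eq:Omega} converges for large $u_i$ and continues to the universal cover of $\{\Delta_1\cdots\Delta_N\ne0\}$. It becomes single-valued when the Eisenstein series $E_2$ is replaced by $E_2-3/(\pi\operatorname{Im}\tau)$. Admissible insertions determine the entire cohomological field theory of $X$: see Remark~\ref{rem:all}.

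Now let $\cX$ be a three-dimensional orbifold with projective coarse space $\overline X$, whose only orbifold points are $N$ points of type $[\C^3/\mu_3]$, with weights $(1,1,1)$. Let $X\to\overline X$ be the crepant resolution, so that each $S_i$ is a plane. We let $m^\beta$ depend only on the image of $\beta$ in $H_2(\overline X;\Q)$. Define $\Omega^\cX_{g,d}$ as in \eqref{eq:Omega}, with the parameter $\sum t_iS_i$ replaced by $\sum\frt_i\unit_{1/3,i}$; here $\unit_{1/3,i}$ is the class of age one at the $i$th point. Put $\xi=e^{2\pi\iu/3}$ and $r=\Gamma(\frac13)^3/\Gamma(\frac23)^3$. The modular parameters of Coates--Iritani \cite{CI} are
\[
\tau_Y=-\frac12-\frac1{6\pi\iu}\frac{\partial^2F^0}{\partial t^2},\qquad
\tau_\orb=r\,\frac{3\tau_Y+1-\xi}{3\tau_Y+1-\xi^2}.
\]

\begin{maintheorem}[see \S\ref{sec:CRC}]\label{thm:B}
Take as insertions classes from $H^*(\overline X;\Q)$, together with $\mathsf s_i$ on $X$ and $(d\frt_i/du_i)\unit_{1/3,i}$ in its place on $\cX$. For all $g,n,d$:
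\begin{itemize}
\item[(1)] $\Omega^X_{g,d}$ is a holomorphic function of $(\tau_{Y,i})\in\HH^N$;
\item[(2)] $\Omega^\cX_{g,d}$ is a holomorphic function on the polydisc $|\tau_{\orb,i}|<r$;
\item[(3)] in each $\tau_{Y,i}$, $\Omega^X_{g,d}$ is a finite sum of quasi-modular functions for $\Gamma_1(3)$ with characters of order dividing $3$;
\item[(4)] \emph{(Crepant Resolution Conjecture)} after analytic continuation along $u_i>0$,
\[
\Omega^\cX_{g,d}=\sum_\Gamma\frac1{|\Aut\Gamma|}\,\iota_*\Big(\prod_v\Omega^X_{g_v,d_v}\Big).
\]
The sum is over the finitely many connected graphs of total genus $g$ and degree $d$ whose vertices of degree zero are stable. The legs carry the insertions, and each edge carries
\[
\sum_{i=1}^N\frac{S_i\otimes S_i}{2\pi\iu\,(3\tau_{Y,i}+1-\xi^2)}.
\]
\end{itemize}
\end{maintheorem}

The main theorem of \cite{CI} is, up to additive constants, the case $\cX=\PP(1,1,1,3)$, $d=n=0$ of Theorem~\ref{thm:B}, integrated over $\Mbar_g$. Theorem~\ref{thm:B} applies equally to the hypersurface of degree $18$ in $\PP(1,1,1,6,9)$, and to the quotient of $(\C/\Z[\xi])^3$ by $\mu_3$ with its $27$ singular points.

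\subsection{Summary of the Argument}
We borrow from \cite{CI} the idea of applying the Givental--Teleman formula to the compactification $M=\PP(K_S\oplus\cO_S)$. When $S$ is not toric there is no Landau--Ginzburg model at hand. Instead we find a frame in which the Frobenius algebra of $M$ is expressed through the single operator $u+c\,\circ$ on $H^*(S)$ (\S\ref{sec:genus0}). In this frame one transcendental function $\kappa$ remains, and it enters only the grading operator. A gauge transformation linear in $z$ removes it (\S\ref{sec:higher}). We then compute $F^1$ in two ways. The comparison gives an identity for $\eta(\tau)^{24}$, from which the elliptic curve and the relation between $\kappa$ and $E_2$ follow (\S\ref{sec:modularity}).

To reach $X$ we degenerate to the normal cone of the $S_i$. All dependence on $t_i$ then sits in the classes of $M$ relative to its divisor at infinity. These are recovered from absolute classes of $M$ by a triangular system that respects the anomaly equation (\S\ref{sec:global}). Finally, $\PP(1,1,1,3)$ is described by the same formulas with a different value of $\kappa$ (\S\ref{sec:CRC}).

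\begin{remark}[Related work]
The anomaly equation originates in \cite{BCOV}. Quasi-modularity for local geometries was predicted in \cite{ABK}; see \cite{ASYZ} for del Pezzo surfaces. For local $\PP^2$ it was proved in \cite{CI} and by Lho--Pandharipande \cite{LP1,LP2}, whose formulation of the crepant resolution correspondence we use in Theorem~\ref{thm:CRC}. Other toric Calabi--Yau threefolds are treated in \cite{FRZZ,FLYZ}, the refined theory of local $\PP^2$ in \cite{BS}, and crepant transformations of compact weak Fano toric orbifolds in \cite{CIFock}. These results concern toric targets. Lee--Wang--Wang \cite{LWW} study quantum cohomology under del Pezzo transitions, also using Brown's theorem.

The cycle-valued shape of our anomaly equation, and the idea of passing it through a degeneration, come from work of Oberdieck--Pixton on elliptic fibrations \cite{OPix}. The triangular system is a cycle-valued version of those in \cite{MP,HLR}. We do not study the expansions at $\Delta=0$; for the conifold gap see \cite{Brini,FCCZ,CGYZ}.
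\end{remark}

\section{Notation and Preliminaries}

\subsection{Gromov--Witten Classes}
We take $\Mbar_{g,n}$ to be a point when $2g-2+n\le0$, so that \eqref{eq:Omega} is then a series of numerical invariants. If in addition $d=0$, we declare it to be zero. For any connected graph with genus-labelled vertices, gluing followed by stabilization defines a map $\iota\colon\prod_v\Mbar_{g_v,n_v}\to\Mbar_{g,n}$. The vertices need not be stable: attaching a vertex of type $(0,1)$ forgets a marking, and attaching one of type $(0,2)$ relabels it. Curve classes are taken modulo torsion. We write $|x|$ for the complex degree of a class $x$, and suppress the signs due to odd classes.

\subsection{The Del Pezzo Surface}\label{sec:surface}
Let $H_S=H^*(S;\Q)$, with Poincar\'e pairing $(\cdot,\cdot)$ and point class $\pt$. Let $R_0=\Q[H_2(S;\Z)]$. We write $m^\beta=e^{\sigma\cdot\beta}$ with $\sigma\in H^2(S;\C)$, and $\partial_Dm^\beta=(D\cdot\beta)m^\beta$ for $D\in H^2(S)$. The small quantum product $\circ$ is defined on $H_S\otimes R_0$. This algebra is generated by $H^2(S)$, since $c\circ c$ equals $c^2\pt$ plus terms of lower cohomological degree. Put
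\[
A=u+c\,\circ,\qquad \Delta=\det A,\qquad R=R_0[u,\Delta^{-1}]\ \subset\ \cO=R_0(\!(u^{-1})\!),
\]
\[
\gamma_0=(1,A^{-1}1),\qquad\gamma_1=(1,A^{-1}\pt),\qquad\gamma_2=(\pt,A^{-1}\pt).
\]
The element $\gamma_0=c^2u^{-3}+\cdots$ is a unit in $\cO$. The mirror map is
\[
t=\log u+\sum_{c\cdot\beta\ge2}(-1)^{c\cdot\beta-1}(c\cdot\beta-1)!\,
\big\langle\pt\,\psi^{c\cdot\beta-2}\big\rangle^S_{0,1,\beta}\,m^\beta u^{-c\cdot\beta}.
\]
A prime on a function denotes $\partial/\partial u$. We define $\kappa\in\cO$ by
\begin{equation}\label{eq:kappa}
\varpi'/\varpi=-\gamma_1-\kappa\gamma_0,
\end{equation}
and prove the formula for $\kappa$ in Theorem~\ref{thm:A} later.

\begin{example}\label{ex:P2}
For $S=\PP^2$ we have $\Delta=u^3+27m$, $\gamma_0=9/\Delta$ and $\gamma_1=u^2/\Delta$. At $m=1$, the variables called $y$ and $t$ in \cite{CI} are our $u^{-3}$ and $-3t$.
\end{example}

\begin{lemma}[cf.~\cite{BM}]\label{lem:simple}
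For general $m$ the roots of $\Delta$ are simple, and every eigenvector $e$ of $c\,\circ$ satisfies $(1,e)\neq0$.
\end{lemma}

\begin{proof}
The first claim is clear for $\PP^2$, and for $\PP^1\times\PP^1$, where the roots are $\pm2\sqrt{m_1}\pm2\sqrt{m_2}$. Any other $S$ is a blow-up of $\PP^2$. Let $S\to\bar S$ contract one of its exceptional curves $\ell$, and put $w=m^{-\ell}$. By \cite[\S5]{GP}, the only class with $\beta\cdot\ell<0$ that contributes to $\circ$ is $\ell$, and the classes with $\beta\cdot\ell=0$ have the same invariants as on $\bar S$. So on $H_S=H_{\bar S}\oplus\Q\ell$ the matrix of $c\,\circ$ is polynomial in $w$, except for a term $-1/w$ in the last diagonal entry. At $w=0$ its first block is the corresponding matrix for $\bar S$. Hence $w\Delta_S\to-\Delta_{\bar S}$ as $w\to0$. One root tends to infinity and the others to the roots of $\Delta_{\bar S}$, and we conclude by induction.

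When the spectrum is simple, each eigenline is spanned by an idempotent $\epsilon$, and $(1,\epsilon)=(\epsilon,\epsilon)\ne0$.
\end{proof}

\subsection{Admissible Insertions}\label{sec:admissible}
The \emph{admissible insertions} on $X$ are:
\begin{itemize}
\item classes $\alpha\in H^j(X;\Q)$, $j\ne2$, with $\int_{S_i}\alpha=0$ for all $i$;
\item the classes $\widehat D=D+\sum_i(\partial_Dt_i)S_i$ for $D\in H^2(X;\Q)$, where $\partial_D$ is taken at fixed $u_i$;
\item the classes $\mathsf s_i=\varpi_iS_i$.
\end{itemize}
Classes of the first kind restrict to zero on the $S_i$ when $j>0$.

\begin{remark}\label{rem:all}
Admissible insertions span the orthogonal complement of the $S_i$. Let $*$ be the quantum product of the cohomological field theory $\sum_dq^d\Omega^X_{g,d}$. By Proposition~\ref{prop:frame} below, the matrix $(\mathsf s_i*\mathsf s_i,\mathsf s_j)$ is diagonal and invertible modulo $q$. So the classes $\mathsf s_i*\mathsf s_i$ span the remaining directions. Inserting $\mathsf s_i*\mathsf s_i$ amounts to inserting $\mathsf s_i$ twice and restricting to the boundary divisor where the two markings meet. Therefore Theorem~\ref{thm:A}(2) holds for a full frame of $H^*(X)$.
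\end{remark}

\section{Quantum Cohomology of the Compactification}\label{sec:genus0}

Let $M=\PP(K_S\oplus\cO_S)$. Let $E$ be the section with normal bundle $K_S$, and let $P$ be the section at infinity. Then
\[
P=E+c,\qquad PE=0,\qquad c_1(M)=2P.
\]
We work at the point $T=\sigma+P\log q+tE$ of $H^2(M)$, with quantum product $*$. A curve class of $P$-degree $k$ over $\beta\in H_2(S)$ has weight $m^\beta q^ke^{t(k-c\cdot\beta)}$, so all Gromov--Witten classes have coefficients in $\cO[q]$. Curves with $k=0$ lie in $E$. By dimension, the series with divisor insertions are therefore those of $K_S$. Let $\mu(x)=(|x|-\frac32)x$ be the grading operator.

\begin{proposition}\label{prop:frame}
There are $\cO[q^{\pm1}]$-linear isomorphisms $a\mapsto s_a$ and $a\mapsto r_a$ from $H_S$ onto $H^2(M)\oplus H^6(M)$ and $H^0(M)\oplus H^4(M)$ such that, with $v=\pt+\kappa\cdot1$:
\begin{itemize}
\item[(a)] $s_1=\varpi E$, \ $s_D=D+(\partial_Dt)E$ for $D\in H^2(S)$, \ and $r_1=q\cdot1$;
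\item[(b)] $(s_a,s_b)=(r_a,r_b)=0$ and $(s_a,r_b)=(a,b)$;
\item[(c)] $P*s_a=r_a$, \ $P*r_a=q\,s_{Aa}$, \ and $s_a*s_b=r_{A^{-1}(a\circ b)}$;
\item[(d)] $\mu s_a=-\frac12s_a+2(a,1)s_v$ and $\mu r_a=\frac12r_a-2(a,v)r_1$.
\end{itemize}
Moreover
\begin{equation}\label{eq:Riccati}
\kappa'=\gamma_2+2\kappa\gamma_1+\kappa^2\gamma_0,\qquad \varpi^3\,\partial_t^3F^0=\gamma_0.
\end{equation}
\end{proposition}

\subsection{Hypergeometric Series}
For $a\in H_S$ put $J_{a,0}=a$, and for $\beta\neq0$ define $J_{a,\beta}$ by $(J_{a,\beta},b)=\langle a,b/(z-\psi)\rangle^S_{0,2,\beta}$. Give $z$ degree $1$ and $q$ degree $2$. For homogeneous $a$, the class $J_{a,\beta}$ has degree $|a|-c\cdot\beta$. The series $J_a=e^{\sigma/z}\sum m^\beta J_{a,\beta}$ satisfies $z\partial_DJ_a=J_{D\circ a}$. For $j,k\in\Z$ set
\[
(x)_k=\frac{\prod_{i\le k}(x+iz)}{\prod_{i\le0}(x+iz)},\qquad
\Phi_j=\sum_{k\in\Z}\frac{q^{k+P/z}\,u^{k-j+E/z}}{(P)_k\,(E)_{k-j}}.
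\]
The terms with $k<\min(0,j)$ vanish, because $PE=0$. Termwise,
\[
z\partial_u\Phi_j=\Phi_{j+1},\qquad z\partial_q\Phi_j=\Phi_{j-1},\qquad q\Phi_{j-1}-u\Phi_{j+1}=(c+jz)\Phi_j.
\]
For homogeneous $a$ and $l\in\Z$ define the series of degree $l$
\[
I_{a,l}=e^{\sigma/z}\sum_\beta m^\beta J_{a,\beta}\,\Phi_{c\cdot\beta+l-|a|},
\]
and extend linearly in $a$. For constant homogeneous $a$ we obtain
\begin{gather}
z\partial_uI_{a,l}=I_{a,l+1},\qquad z\partial_qI_{a,l}=I_{a,l-1},\label{eq:shift}\\
z\partial_DI_{a,l}=I_{D\circ a,l+1},\label{eq:D}\\
I_{Aa,l+1}=qI_{a,l-1}+z(|a|-l)I_{a,l}.\label{eq:A}
\end{gather}
Here \eqref{eq:D} holds because the coefficient of $m^\beta$ in $D\circ a$ has degree $|a|+1-c\cdot\beta$. Equation \eqref{eq:A} combines \eqref{eq:D} for $D=c$ with the last relation for $\Phi_j$.

Let $\cJ=e^{T/z}\cJ_0$ be the fundamental solution for $M$, where
\[
(\cJ_0y,x)=(y,x)+\langle y,x/(z-\psi)\rangle^M_{0,2}
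\]
and the correlator is summed over curve classes with the weights above. For any derivation $\partial$ in the parameters, $z\partial(\cJ y)=\cJ(z\partial y+\partial T*y)$. Brown's theorem \cite[Theorem~1]{Brown} says that $I_{1,0}$ lies on Givental's cone for $M$, up to the usual factor and sign of $z$. Expanding the terms with $k=0$ gives $I_{1,0}=1+T/z+O(z^{-2})$, where $t=t(u)$. Hence $I_{1,0}=\cJ1$.

\subsection{The Proof of Proposition~\ref{prop:frame}}
Define $s_a=\cJ^{-1}I_{a,1}$ and $r_a=P*s_a$. By \eqref{eq:shift} and \eqref{eq:D}, each $I_{a,l}$ is an $R_0$-linear combination of series obtained from $I_{1,0}$ by applying $z\partial_u$, $z\partial_q$ and $z\partial_D$. So $s_a$ involves no negative powers of $z$, and $s_1$, $s_D$ are as in (a).

Now look at the terms of $I_{a,1}$ according to the power $q^k$.
\begin{itemize}
\item For $k\ge1$ they are $O(z^{-1})$, by homogeneity.
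\item For $k<0$ there is a single term, with $a=\pt$ and $\beta=0$. It equals $\pt_M/q+O(z^{-1})$.
\item For $k=0$, a positive power of $z$ would require a component in $H^0(M)$. There is none. If $c\cdot\beta\ge|a|$ the term is divisible by $E$. Otherwise $J_{a,\beta}$ has positive degree and no positive power of $z$.
\end{itemize}
Since $\cJ=1+O(z^{-1})$, it follows that $s_a$ is independent of $z$, and that
\begin{equation}\label{eq:s}
s_a\in(a,1)\,\pt_M/q+H^2(M)\otimes\cO.
\end{equation}
As $\varpi$ is a unit, $s$ is an isomorphism onto $H^2\oplus H^6$. For the moment define $v\in H_S\otimes\cO$ by $s_v=\pt_M/q$. Then \eqref{eq:shift} gives
\begin{equation}\label{eq:I02}
\cJ^{-1}I_{a,2}=s_1*s_a+z(\partial_us)(a),\qquad \cJ^{-1}(qI_{a,0})=r_a-z(a,1)s_v.
\end{equation}

Taking $a=1$ in the second equation gives $r_1=q$. Thus $s_1$ is invertible, with inverse $P/q$. Equation \eqref{eq:D} with $l=1$ gives $s_D*s_a=s_1*s_{D\circ a}$ at $z=0$. Since $H^2(S)$ generates, $a\mapsto s_1^{-1}*s_a$ is a ring homomorphism, that is, $s_a*s_b=s_1*s_{a\circ b}$. Therefore
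\[
(s_a,r_b)=(1,P*s_1*s_{a\circ b})=q\,(1,s_{a\circ b})=(a,b)
\]
by \eqref{eq:s}. By homogeneity $r_a\in H^0\oplus H^4$. This proves (b), and shows that $r$ is an isomorphism.

Note that $(|a|-1)a=(a,1)\pt-(a,\pt)1$. Substituting \eqref{eq:I02} in \eqref{eq:A} with $l=1$, and comparing powers of $z$, we find
\[
s_1*s_{Aa}=r_a,\qquad (\partial_us)(Aa)=(a,1)\,s_{\pt-v}-(a,\pt)\,s_1.
\]
The first identity completes (c). In the second take $a=A^{-1}1$. The left side is then $(\varpi'/\varpi)s_1$, so $\gamma_0(\pt-v)=(\varpi'/\varpi+\gamma_1)1$. By \eqref{eq:kappa}, $v=\pt+\kappa\cdot1$.

The $H^6$-component of $s_a$ is $(a,1)s_v$, and the $H^0$-component of $r_a$ is $(r_a,s_v)r_1=(a,v)r_1$. This is (d). The second identity above now reads $(\partial_us)(b)=-(A^{-1}b,v)s_1$. Since $s_v$ does not depend on $u$, we get $\kappa'=(A^{-1}v,v)$. Finally $\varpi^3\partial_t^3F^0=(s_1*s_1,s_1)=\gamma_0$, by (b) and (c). \qed

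\section{Higher Genus on the Compactification}\label{sec:higher}

\subsection{Removing $\kappa$}
We use the left action of Givental's group on cohomological field theories with unit, with the conventions of \cite[\S2]{PPZ}. Teleman's theorem \cite[Theorem~1]{Tel} says the following; see also \cite[\S3]{PPZ}, and \cite{CIconv} for formal Novikov variables. Suppose that a smooth projective variety or orbifold has only even cohomology, and that quantum multiplication $U$ by the Euler field has distinct eigenvalues. Then its Gromov--Witten classes equal $\sR.\omega$, where $\omega$ is the topological field theory of the quantum product and $\sR=1+\sR_1z+\cdots$ is the unique solution of
\begin{equation}\label{eq:R}
[\sR_{j+1},U]=(j+\mu)\sR_j.
\end{equation}

For $M$ we have $U=2P*$. Write $\Omega^M=\sum_kq^k\Omega^M_{g,k}$ for its cohomological field theory, graded by $P$-degree. Let $V$ be the $R[q^{\pm1}]$-span of the $s_a$ and $r_a$, $a\in H_S$. By Proposition~\ref{prop:frame}, $V$ is a Frobenius algebra over $R[q^{\pm1}]$. Define $\nu(x)=(s_1,x)s_1$. Then $\nu$ is self-adjoint, $\nu^2=0$, and $\nu(1)=0$.

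\begin{proposition}\label{prop:gauge}
There is a cohomological field theory $\Omega^0$ on $V$, with coefficients in $R[q^{\pm1}]$, such that $\Omega^M=(1+z\kappa\nu).\Omega^0$.
\end{proposition}

\begin{proof}
Let $K$ be an algebraic closure of $\Frac R_0$, and write $\Delta=\prod(u+\alpha_j)$. The $\alpha_j\in K$ are distinct by Lemma~\ref{lem:simple}. The eigenvalues of $U$ are $\pm2\sqrt{q(u+\alpha_j)}$. Adjoining them to $B=K[u,\Delta^{-1},q^{\pm1}]$ gives a Galois extension in which their differences are units.

Let $\mu^0$ be given by the formulas in Proposition~\ref{prop:frame}(d) with $v=\pt$. It is skew-adjoint, so \eqref{eq:R} with $\mu^0$ in place of $\mu$ has a unique solution $\sR^0$ over this extension. By uniqueness $\sR^0$ is defined over $B$, and so is $\Omega^0:=\sR^0.\omega$.

Evaluating on $s_a$ and $r_a$ gives
\[
\mu-\mu^0=\kappa[\nu,U],\qquad \mu\nu=-\tfrac12\nu,\qquad \nu\mu^0=\tfrac12\nu.
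\]
These identities imply
\[
(z\partial_z+U/z+\mu)\circ(1+z\kappa\nu)=(1+z\kappa\nu)\circ(z\partial_z+U/z+\mu^0).
\]
Equation \eqref{eq:R} means $(z\partial_z+U/z+\mu)\circ\sR=\sR\circ(z\partial_z+U/z)$. Hence $\sR=(1+z\kappa\nu)\sR^0$, and $\Omega^M=(1+z\kappa\nu).\Omega^0$.

It follows that $\Omega^0=(1-z\kappa\nu).\Omega^M$ also has coefficients in $\cO[q^{\pm1}]$. As $\Delta$ is monic, $K[u,\Delta^{-1}]\cap\cO=R$.
\end{proof}

Explicitly, $(1+z\kappa\nu).\Omega^0$ is the sum over stable graphs with $\Omega^0$ at the vertices, $1-\kappa\psi\nu$ on the legs, and $\kappa\,s_1\otimes s_1$ on the edges. There is no translation term, because $\nu(1)=0$.

\subsection{Genus One}

\begin{lemma}\label{lem:F1}
$\partial_uF^1=-\dfrac{\varpi'}{2\varpi}-\dfrac{\Delta'}{12\Delta}$.
\end{lemma}

\begin{proof}
Let $\{\phi\}$ be an orthonormal eigenbasis for $U$, with eigenvalues $U_\phi$. The genus-one case of the reconstruction theorem is \cite{DZ}
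\[
dF^1=\frac14\sum_{\phi\ne\tilde\phi}(\phi,\mu\tilde\phi)^2\,d\log(U_\phi-U_{\tilde\phi})-\frac1{24}\sum_\phi d\log(\phi,1).
\]
Set $q=1$. Choose an orthonormal eigenbasis $\{e_j\}$ of $A$, independent of $u$, with eigenvalues $a_j=u+\alpha_j$. Put $x_j=(1,e_j)$ and $y_j=(v,e_j)$. The vectors $\phi$ are $(r_{e_j}+b\,s_{e_j})/\sqrt{2b}$ with $b=\pm\sqrt{a_j}$. They satisfy $U_\phi=2b$ and $(\phi,1)^2=bx_j^2/2$. So the second sum contributes $-\frac1{48}\Delta'/\Delta$.

If $\tilde\phi$ corresponds to $(e_k,\tilde b)$, then Proposition~\ref{prop:frame}(d) gives
\[
(\phi,\mu\tilde\phi)^2=\frac{\big(b(\frac12\delta_{jk}-2x_jy_k)-\tilde b(\frac12\delta_{jk}-2x_ky_j)\big)^2}{4b\tilde b},
\qquad \partial_u\log(b-\tilde b)=-\frac1{2b\tilde b}.
\]
The first expression vanishes for $\phi=\tilde\phi$, so we may sum the product over all signs of $b$ and $\tilde b$. Using $\sum x_j^2=(1,1)=0$, the first sum contributes
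\[
-\frac14\sum_{j,k}\frac{(\frac12\delta_{jk}-2x_jy_k)^2}{a_k}=-\frac{\Delta'}{16\Delta}+\frac12(1,A^{-1}v).
\]
By \eqref{eq:kappa}, $(1,A^{-1}v)=-\varpi'/\varpi$.
\end{proof}

\section{Modularity}\label{sec:modularity}

\subsection{An Eta Identity}
Let $C\subset S$ be a smooth anticanonical curve. Let $\Mbar_1(S/C,\beta)$ be the space of genus-one relative stable maps with maximal tangency, and set
\[
b_\beta=\frac{(-1)^{c\cdot\beta+1}}{c\cdot\beta}\int_{[\Mbar_1(S/C,\beta)]^\vir}\lambda_1,\qquad
G=\frac{\chi t}{24}+\sum_{\beta\neq0}b_\beta Q^\beta.
\]
We need the genus-one cases of two theorems, both valid for every del Pezzo surface. The first is due to Bousseau--Fan--Guo--Wu \cite[Theorem~1.2]{BFGW}. With $\eta$ the Dedekind eta function and $\tau$ as in \eqref{eq:tau}, it gives
\begin{equation}\label{eq:BFGW}
\partial_tF^1=-\partial_tG-\partial_t\log\eta(\tau).
\end{equation}
The second is due to Brini--Schuler \cite[Theorem~A2]{BS}. If $\C^\times$ scales the fibres of $K_S$ with weight $\varepsilon$, it gives the equivariant integral
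\begin{equation}\label{eq:BS}
\int_{[\Mbar_{1,0}(K_S,\beta)]^\vir}\lambda_1=\varepsilon\,b_\beta.
\end{equation}
For $\PP^2$, the paper \cite{BFGW} uses known modularity to compute $G$. We argue in the opposite direction.

\begin{lemma}\label{lem:G}
$\partial_uG=\Delta'/(24\Delta)$.
\end{lemma}

\begin{proof}
Let $\star$ be the equivariant quantum product of $K_S$, and let $E_\varepsilon=\varepsilon-c$. On $\Mbar_{1,1}$ we have $\lambda_1=\frac1{24}\iota_*[\Mbar_{0,3}]$. So \eqref{eq:BS} and the divisor equation give $\tr(E_\varepsilon\star)=24\,\varepsilon\,\partial_tG$.

For $j\geq0$ put $\Psi_j=(z\partial_u)^ju^{E_\varepsilon/z}$, so that $u\Psi_{j+1}=(\varepsilon-c-jz)\Psi_j$. For $l\ge|a|$ define $I^\varepsilon_{a,l}$ like $I_{a,l}$, with $\Psi$ in place of $\Phi$. The first equation in \eqref{eq:shift} and equation \eqref{eq:D} still hold, while \eqref{eq:A} becomes
\[
I^\varepsilon_{Aa,l+1}=\big(\varepsilon+z(|a|-l)\big)I^\varepsilon_{a,l}.
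\]
By \cite[Theorem~4.6]{CCIT1}, $I^\varepsilon_{1,0}=1+(\sigma+tE_\varepsilon)/z+O(z^{-2})$ is the equivariant $J$-function $\cJ^\varepsilon1$ of $K_S$. Each $I^\varepsilon_{a,2}$ is a combination of second derivatives of it, so $(\cJ^\varepsilon)^{-1}I^\varepsilon_{a,2}$ is polynomial in $z$. Let $\rho_a$ be its value at $z=0$. The displayed relation for $l=2$ gives
\[
\varpi E_\varepsilon\star\rho_{Aa}=\varepsilon\rho_a.
\]
The map $\rho$ has non-zero determinant, since its term of Novikov degree zero is $a\mapsto a\,(E_\varepsilon/u)^{2-|a|}$. Thus $\varpi E_\varepsilon\star$ is conjugate to $\varepsilon A^{-1}$, whose trace is $\varepsilon\Delta'/\Delta$.
\end{proof}

Inserting Lemmas~\ref{lem:F1} and~\ref{lem:G} into \eqref{eq:BFGW}, and comparing leading terms at $u=\infty$, we obtain the first of the identities
\begin{equation}\label{eq:eta}
\eta(\tau)^{24}=(-1)^{c^2}m^c\,\varpi^{12}\Delta,\qquad 2\pi\iu\,\tau'=-\gamma_0/\varpi^2.
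\end{equation}
The second follows from \eqref{eq:tau} and \eqref{eq:Riccati}.

\subsection{The Mirror Family}

\begin{theorem}\label{thm:curve}
The series $f_2=E_2(\tau)/\varpi^2-12\kappa$, $f_4=E_4(\tau)/\varpi^4$ and $f_6=E_6(\tau)/\varpi^6$ are monic polynomials in $R_0[u]$, of degrees $2$, $4$ and $6$. They satisfy $f_4^3-f_6^2=1728(-1)^{c^2}m^c\Delta$. Theorem~\ref{thm:A}(1) holds for every value of $m$.
\end{theorem}

\begin{proof}
\emph{Rationality.} The logarithmic derivative of \eqref{eq:eta} gives
\begin{equation}\label{eq:f2}
f_2=(12\gamma_1-\Delta'/\Delta)/\gamma_0.
\end{equation}
Let $\theta=(2\pi\iu)^{-1}\partial_\tau=-(\varpi^2/\gamma_0)\partial_u$. By \eqref{eq:kappa} and \eqref{eq:Riccati},
\[
\theta(\varpi^kf)=\varpi^{k+2}\big(k\kappa f+(k\gamma_1f-f')/\gamma_0\big),\qquad
\theta(\varpi^2\kappa)=\varpi^4(\kappa^2-\gamma_2/\gamma_0).
\]
Substitute $E_2=\varpi^2(12\kappa+f_2)$ into Ramanujan's identities $E_4=E_2^2-12\theta E_2$ and $E_6=E_2E_4-3\theta E_4$. All terms involving $\kappa$ cancel, so $f_4$ and $f_6$ are rational in $u$. The formula for $f_4^3-f_6^2$ is \eqref{eq:eta}.

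\emph{Periods.} The vectors $(\varpi,\kappa\varpi)$ and $2\pi\iu\tau(\varpi,\kappa\varpi)+(0,1/\varpi)$ solve the linear system
\begin{equation}\label{eq:system}
\mathbf y'=\begin{pmatrix}-\gamma_1&-\gamma_0\\ \gamma_2&\gamma_1\end{pmatrix}\mathbf y.
\end{equation}
Its matrix is $O(1/u)$, so these series converge near $u=\infty$ for every $m$. By the Weierstrass uniformization, the curve in Theorem~\ref{thm:A}(1) has period lattice $2\pi\varpi(\Z+\tau\Z)$ there. Hence all its periods are first components of solutions of \eqref{eq:system}. Both identities \eqref{eq:eta} are invariant under $\mathrm{SL}(2,\Z)$. So the formulas for $f_2,f_4,f_6$ hold for any oriented basis of the lattice, with $\kappa$ defined by \eqref{eq:kappa}.

\emph{Absence of poles.} Fix a general $m$ and a point $u_0\in\C$. Suppose that $\Delta(u_0)\ne0$. Then the periods have no monodromy around $u_0$, so the $j$-invariant has no pole there. Since $f_4^3$ is a constant times $j\Delta$, both $f_4$ and $f_6$ are regular, and the curve is smooth at $u_0$. Thus $\varpi(u_0)\ne0$ and $\tau(u_0)\in\HH$, so $\kappa$ and $f_2$ are regular too.

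Suppose that $\Delta(u_0)=0$. Let $e$ be a unit vector in $\ker A(u_0)$, and put $x=(1,e)$, $y=(\pt,e)$. The residue of \eqref{eq:system} is $\left(\begin{smallmatrix}-xy&-x^2\\y^2&xy\end{smallmatrix}\right)$, and $x\neq0$ by Lemma~\ref{lem:simple}. So the monodromy is unipotent and non-trivial. The invariant solution is holomorphic, with value at $u_0$ a non-zero multiple of $(x,-y)$. Choose the basis of the lattice so that $\varpi$ is invariant. Then $\varpi^{-1}$ and $\kappa$ are holomorphic at $u_0$, and $\operatorname{Im}\tau\to\infty$. Hence $f_2,f_4,f_6$ are bounded near $u_0$.

Thus $f_k\in(\Frac R_0)[u]\cap\cO=R_0[u]$. The leading terms are read off from $\varpi\sim1/u$ and \eqref{eq:f2}.
\end{proof}

\begin{corollary}\label{cor:transcendental}
For every value of $m$, the function $\kappa$ is transcendental over $\C(u)$.
\end{corollary}

\begin{proof}
The $j$-invariant is a non-constant rational function of $u$, and $E_2E_4/E_6=(12\kappa+f_2)f_4/f_6$. If $\kappa$ were algebraic, then $E_2E_4/E_6$ would be algebraic over $\C(j)$. But $E_2,E_4,E_6$ are algebraically independent.
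\end{proof}

So $R[\kappa]\subset\cO$ is a polynomial ring over $R$, and $\partial_\kappa$ is a well-defined derivation of it. The same holds for the ring in Theorem~\ref{thm:A}(2), since the $\kappa_i$ depend on separate variables $u_i$.

\section{From the Compactification to an Arbitrary Threefold}\label{sec:global}

Let $\Theta$ be a collection of classes $\Theta_{g,d}(x_1,\dots,x_n)$, polynomial in $\kappa$, with a distinguished insertion $\mathsf s$. Its \emph{defect} is
\[
\An(\Theta)_{g,d}(x)=\partial_\kappa\Theta_{g,d}(x)-\frac12\iota_*\Theta_{g-1,d}(x,\mathsf s,\mathsf s)
-\frac12\sum\iota_*\big(\Theta_{g_1,d_1}(x_I,\mathsf s)\otimes\Theta_{g_2,d_2}(x_J,\mathsf s)\big),
\]
with the sum as in Theorem~\ref{thm:A}(3). On $M$ we take $\mathsf s=s_1$.

\subsection{Descendants at Infinity}
On $M$ we allow two kinds of insertion. The \emph{interior} insertions are $1$, $s_1$ and $s_D$. The insertions \emph{at infinity} are the elements $x(z)\in P\cdot H_S[z]$, where $z$ stands for the descendant class $\psi$ on the space of stable maps.

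\begin{proposition}\label{prop:desc}
With these insertions, $\Omega^M_{g,k}$ has coefficients in $R[\kappa]$, and $\An(\Omega^M)=0$.
\end{proposition}

\begin{proof}
Assume first that $2g-2+n>0$. The elements $1+z\kappa\nu$ form a one-parameter group. So for $y_j\in V$, Proposition~\ref{prop:gauge} gives
\begin{equation}\label{eq:ancestor}
\begin{split}
\partial_\kappa\Omega^M_g(y)={}&-\sum_j\psi_j\,\Omega^M_g(\dots,\nu y_j,\dots)+\frac12\iota_*\Omega^M_{g-1}(y,s_1,s_1)\\
&+\frac12\sum_{\text{stable}}\iota_*\big(\Omega^M_{g_1}(y_I,s_1)\otimes\Omega^M_{g_2}(y_J,s_1)\big),
\end{split}
\end{equation}
where $\psi_j$ lives on $\Mbar_{g,n}$. Interior insertions lie in $V$ and are killed by $\nu$.

Let $x$ be an insertion at infinity, and put $Y(z)=\cJ_0^*(z)x(z)$, where $\cJ_0^*$ is the adjoint. The ancestor--descendant relation \cite{KM} comes from an identity of divisors on the space of stable maps, and so holds for classes. It says that inserting $x$ is the same as inserting the polynomial part $Y_+(\psi_j)$. By \eqref{eq:I02},
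\begin{equation}\label{eq:Y}
(Y,s_a)=(x,e^{-T/z}I_{a,1}),\qquad
(Y,r_a)=q\,(x,e^{-T/z}I_{a,0})+z(a,1)(Y,s_\pt+\kappa s_1).
\end{equation}
The pairings with $x$ involve only restrictions to the divisor $P$, on which $E=0$:
\[
e^{-T/z}I_{a,l}\big|_P=\sum_{\substack{\beta,\,k\\ j=k-c\cdot\beta-l+|a|\ge0}}\frac{m^\beta q^ku^j\,J_{a,\beta}}{(c)_k\;j!\,z^j}.
\]
By homogeneity each power of $z$ involves finitely many $k$, and each $k$ finitely many $\beta$. So the coefficients lie in $R_0[u,q^{\pm1}]$. Now \eqref{eq:Y} says that $Y=(1+z\kappa\nu)Y^0$ with $Y^0\in V(\!(z^{-1})\!)$. This proves polynomiality. It also gives
\[
\partial_\kappa Y_+=(z\nu Y)_+=z\nu Y_++\langle x(\psi),s_1\rangle^M_{0,2}\,s_1.
\]
The first term cancels the first sum in \eqref{eq:ancestor}. The second supplies the splittings in which $x$ lies on a factor of type $(0,2)$. All other unstable factors with $k>0$ vanish by dimension. Hence the defect is zero.

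It remains to treat unstable $(g,n)$ with $k>0$. If $\pi$ forgets the last marking, the divisor equation reads
\[
\pi_*\Omega^M_{g,k}(x,P)=k\,\Omega^M_{g,k}(x)+\sum_j\Omega^M_{g,k}\big(\dots,(Px_j/z)_+,\dots\big).
\]
Polynomiality follows by descending induction on $n$ and induction on the degree in $z$. The defect satisfies the same divisor equation, because a factor of degree zero vanishes if it carries both $s_1$ and an insertion at infinity. So it vanishes by the same induction.
\end{proof}

\subsection{Degeneration and the Anomaly Equation}
Let $\Theta_{g,k}(x\,|\,(w_1,\delta_1),\dots,(w_\ell,\delta_\ell))$ denote the connected relative classes of $(M,P)$, pushed to $\Mbar_{g,n+\ell}$ and summed with weights $m^\beta e^{t(k-c\cdot\beta)}$. Here $x$ is a list of interior insertions, the $w_j$ are contact orders with sum $k$, and $\delta_j\in H_S$. In forming $\An(\Theta)$ we treat contact conditions as insertions.

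We use two degenerations to the normal cone.
\begin{itemize}
\item[(i)] $Z=X$ degenerates to the union of $X$ and one copy of $M$ for each $S_i$, attached along $P$.
\item[(ii)] $Z=M$ degenerates to the union of $M$ and a second copy $\widetilde M$, where $P\subset M$ is attached to $\widetilde E\subset\widetilde M$.
\end{itemize}
In both cases we call the copies of $(M,P)$ \emph{inner} and the other component \emph{outer}. We extend the divisors $S_i$ in (i), and $E$ and $P$ in (ii), by proper transform. All other classes are extended by pull-back. Then $S_i$, or $E$, restricts to $E$ on its inner component and to zero on the outer one. Each of our insertions restricts on the inner side to an interior insertion or to zero, and on the outer side to a class independent of $u$.

The degeneration formula \cite{Li} takes the form
\begin{equation}\label{eq:degeneration}
\Omega^Z_{g,d}(x)=\sum_\Gamma\frac{\prod_ew_e}{|\Aut\Gamma|}\,
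\iota_*\Big(\prod_{v\text{ inner}}\Theta_v\prod_{v\text{ outer}}W_v\Big).
\end{equation}
Here $\Gamma$ is a connected bipartite graph, and each edge carries a contact order $w_e$ and the diagonal of $S$. Each $W_v$ is a rational relative class of the outer component, multiplied by a monomial $m^\beta$.

The degree $d$ is the sum of the degrees of the outer vertices. In (i) an outer vertex of class $\beta$ has degree $H\cdot\beta+\sum a_iS_i\cdot\beta$, and $S_i\cdot\beta\ge0$ is its total contact order along $S_i$. In (ii) an outer vertex has degree equal to $c\cdot\beta$ plus its total contact order, where $\beta$ is its image in $S$. Consequently the sum \eqref{eq:degeneration} is finite, and
\begin{equation}\label{eq:positive}
\text{a graph with at least one edge has positive degree.}
\end{equation}

\begin{lemma}\label{lem:Leibniz}
Suppose that $\Theta$ has coefficients in $R[\kappa]$. Then $\An(\Omega^Z)$ is obtained from \eqref{eq:degeneration} by replacing one factor $\Theta_v$ by $\An(\Theta)_v$, and summing over the choice of $v$. In case \emph{(i)}, the defect for $\kappa_i$ involves the vertices belonging to $S_i$.
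\end{lemma}

\begin{proof}
For the term $\partial_\kappa$ this is the Leibniz rule. Expand the other two terms of $\An(\Omega^Z)$ using \eqref{eq:degeneration}. We obtain a sum over connected graphs with one extra edge, which carries $\mathsf s\otimes\mathsf s$. Both ends of this edge are inner, since $\mathsf s$ vanishes on the outer side. Contract it, raising the genus of the vertex by one if it is a loop. The result is a graph $\Gamma$ from \eqref{eq:degeneration} with a distinguished inner vertex $v$. The graphs giving a fixed pair $(\Gamma,v)$ correspond to the loop and splitting terms of $\An(\Theta)_v$.

The same unstable terms are omitted on both sides. Indeed, by \eqref{eq:positive}, a piece cut off by the extra edge has degree zero exactly when it is a single inner vertex without contact points.
\end{proof}

\subsection{Relative Classes}

\begin{proposition}\label{prop:relative}
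The classes $\Theta$ are given by finite gluing expressions in the absolute classes of Proposition~\ref{prop:desc} and the classes $W$ of \emph{(ii)}. They have coefficients in $R[\kappa]$, and $\An(\Theta)=0$.
\end{proposition}

\begin{proof}
Extend the notation to $\sum w_j\le k$ as follows: add $k-\sum w_j$ unordered contact conditions $(1,1)$, and forget the corresponding markings. Order these classes lexicographically by
\[
\big(k,\ g,\ n+\ell,\ n,\ \textstyle\sum w_j\big),
\]
where $n$ is the number of interior insertions. We claim that for homogeneous $\delta_j$, degeneration (ii) gives
\begin{equation}\label{eq:triangular}
\Omega^M_{g,k}(x,z^{w_1-1}P\delta_1,\dots,z^{w_\ell-1}P\delta_\ell)
=\frac{\Theta_{g,k}(x\,|\,(w_1,\delta_1),\dots,(w_\ell,\delta_\ell))}{\prod_j(w_j-1)!}+\cdots,
\end{equation}
where the omitted terms involve only $W$ and earlier classes $\Theta$.

Only graphs with an inner vertex of degree $k$ and genus $g$ need discussion. Such a graph is a star. Each outer vertex has genus zero and a single edge, of order $w$ say, and its class is $w$ times a fibre of $\widetilde M\to S$. If it has $p$ markings, its moduli space has virtual dimension $w+1+p$. All its evaluation maps to $S$ coincide.

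An unmarked outer vertex is pushed forward to a point. So the class from $S$ on its edge has degree $w+1\le2$. Thus $w=1$, and the inner vertex receives a forgotten contact condition $(1,1)$. The inner vertex therefore carries one of the classes just defined, with one contact marking for each marked outer vertex.

If some outer vertex has at least two markings, then $n+\ell$ drops. If not, but some outer vertex has an interior marking, then $n$ drops. In the remaining case each insertion $z^{w_j-1}P\delta_j$ lies alone on an outer vertex, which is again pushed forward to a point. Let $\delta$ be the class on its edge. A non-zero contribution requires
\[
w_j+|\delta_j|+|\delta|=w+2,\qquad |\delta_j|+|\delta|\le2.
\]
Hence $w\le w_j$. If $w<w_j$ for some $j$, then $\sum w_j$ drops. If $w=w_j$, the vertex contributes $(\delta_j,\delta)$ times the genus-zero relative invariant $\langle\psi^{w-1}\pt\,|\,(w)\rangle=1/w!$ of $\PP^1$ \cite{OP}. This proves \eqref{eq:triangular}.

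The first two assertions follow by induction. Now apply Lemma~\ref{lem:Leibniz} to \eqref{eq:triangular}. The defect of the left side vanishes by Proposition~\ref{prop:desc}. The same induction, applied to $\An(\Theta)$ and its push-forwards forgetting conditions $(1,1)$, shows that $\An(\Theta)=0$.
\end{proof}

\begin{theorem}\label{thm:global}
Parts \emph{(2)} and \emph{(3)} of Theorem~\ref{thm:A} hold.
\end{theorem}

\begin{proof}
Use the finite sum \eqref{eq:degeneration} for degeneration (i). Proposition~\ref{prop:relative} and Theorem~\ref{thm:curve} give (2). Proposition~\ref{prop:relative} and Lemma~\ref{lem:Leibniz} give (3).
\end{proof}

\section{The Crepant Resolution Conjecture}\label{sec:CRC}

\subsection{The Orbifold Compactification}
Let $S=\PP^2$, with hyperplane class $h$, and set $m=1$ on $H_2(S)$. Let $M^\circ=\PP(1,1,1,3)$. It contains a plane $P$ at infinity, of class $3h$, with the same normal bundle as $P\subset M$. Also $c_1(M^\circ)=2P$. By the mirror theorem \cite{CCIT2}, see \cite[\S3.3]{CI}, the series
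\[
I^\circ=\sum_{j,k\ge0}\frac{u^jq^{k+P/z}}{j!\,z^j\,(P)_k}\,
\frac{\prod_{b\le0}(h+bz)^3}{\prod_{b\le(k-j)/3}(h+bz)^3}\,\unit_{\langle(j-k)/3\rangle},
\qquad b\in\tfrac{k-j}3+\Z,
\]
is the $J$-function of $M^\circ$ at $P\log q+\frt\unit_{1/3}$, where
\[
\frt=\sum_{n\ge0}(-1)^n\frac{\prod_{j=0}^{n-1}(\frac13+j)^3}{(3n+1)!}\,u^{3n+1}.
\]
Put $\varpi^\circ=d\frt/du$, and define $\kappa^\circ\in\Q[\![u]\!]$ by \eqref{eq:kappa} with $\varpi^\circ$ in place of $\varpi$. This makes sense because $\varpi^\circ$, $\Delta$ and $\gamma_0$ are units in $\Q[\![u]\!]$.

\begin{proposition}\label{prop:orb}
Consider the insertions $1$, $s_1$ and those at infinity, where $s_1$ means $\varpi^\circ\unit_{1/3}$ on $M^\circ$. Then the classes of $M^\circ$ are obtained from the polynomials $\Omega^M_{g,k}$ by substituting $\kappa^\circ$ for $\kappa$.
\end{proposition}

\begin{proof}
Let $\vartheta=\frac13(zq\partial_q-zu\partial_u)$. Termwise, $I^\circ$ satisfies
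\[
z^2\partial_u\partial_qI^\circ=I^\circ,\qquad \vartheta^3I^\circ=(z\partial_u)^3I^\circ.
\]
For $i=0,1,2$ put $I^\circ_{h^i,l}=(z\partial_u)^{l-i}\vartheta^iI^\circ$, where $(z\partial_u)^{-1}$ means $z\partial_q$. These two equations and $[\vartheta,\partial_u]=\frac z3\partial_u$, $[\vartheta,\partial_q]=-\frac z3\partial_q$ imply \eqref{eq:shift} and \eqref{eq:A}. The same operators produce the series $I_{h^i,l}$ of $M$ from $I_{1,0}$.

Define $s_a$ and $r_a$ as before. Then $s_1=\varpi^\circ\unit_{1/3}$ and $s_c=P-us_1$. We check \eqref{eq:s} for $a=\pt$. In $I^\circ_{\pt,1}$ the $(j,k)$ term of $I^\circ$ is multiplied by $q^{-1}(P+kz)(h+\frac{k-j}3z)^2$.
\begin{itemize}
\item For $k=0$ only $j=0$ survives. It gives $Ph^2/q+O(z^{-1})$, and $Ph^2$ is the point class.
\item For $k=1$ the untwisted terms are divisible by $h^2$. So there is no component along the unit, and no positive power of $z$.
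\item For $k\geq2$ the terms are $O(z^{-1})$, by homogeneity.
\end{itemize}
Thus $s_a$ is independent of $z$, and \eqref{eq:s} holds with $H^2_\orb(M^\circ)\otimes\Q[\![u]\!]$.

The only other use of \eqref{eq:D} in \S\ref{sec:genus0} was to show that $s_c*s_a=s_1*s_{c\circ a}$. This now follows from $s_c=P-us_1$ and $s_1*s_{Aa}=r_a$, the latter being a consequence of \eqref{eq:shift} and \eqref{eq:A}. Hence $r_1=q$ and Proposition~\ref{prop:frame}(b)--(d) hold for $M^\circ$, with $\kappa^\circ$ in place of $\kappa$. As $u^3+27$ has simple roots, the proof of Proposition~\ref{prop:gauge} gives $\Omega^{M^\circ}=(1+z\kappa^\circ\nu).\Omega^0$ with the same $\Omega^0$.

The restriction of $I^\circ$ to $P$ consists of the terms with $k-j\in3\Z_{\geq0}$. It equals the restriction of $I_{1,0}$, since $J_{1,n}=\prod_{b=1}^n(h+bz)^{-3}$ for $\PP^2$. So $I^\circ_{a,l}$ and $I_{a,l}$ have the same restriction for all $a,l$, and \eqref{eq:Y} yields the same $Y^0$. This proves the claim for stable $(g,n)$. The divisor equation gives the remaining cases.
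\end{proof}

\subsection{The Global Correspondence}

\begin{theorem}\label{thm:CRC}
With the insertions of Theorem~\ref{thm:B} and $\frt_i=\frt(u_i)$, the class $\Omega^\cX_{g,d}$ is obtained from the polynomial $\Omega^X_{g,d}$ by substituting $\kappa_i^\circ$ for each $\kappa_i$.
\end{theorem}

\begin{proof}
The degeneration formula holds for orbifolds \cite{AF}. Degenerating $M^\circ$ to the normal cone of $P$ gives the system \eqref{eq:triangular}, with the same outer classes $W$. By Proposition~\ref{prop:orb}, the relative classes of $(M^\circ,P)$ are therefore $\Theta|_{\kappa=\kappa^\circ}$.

Near an orbifold point, $\cX\times\mathbb A^1$ is modelled on the positive orthant in the lattice $\Z^4+\Z(\frac13,\frac13,\frac13,0)$. Perform the weighted blow-up with ray $(\frac13,\frac13,\frac13,1)$ at each such point of the central fibre. The new central fibre is the transverse union of $X$ and $N$ copies of $M^\circ$, with $S_i$ attached to $P$. The twisted sectors lie in these copies, and classes of positive degree from $\overline X$ vanish on them. So $\Omega^\cX$ is given by \eqref{eq:degeneration}, with the same graphs and outer classes as in (i) and with $\Theta|_{\kappa=\kappa^\circ}$ at the inner vertices.
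\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We use three genus-zero facts from \cite[\S10]{CI}, translated by Example~\ref{ex:P2}.
\begin{itemize}
\item The parameter $\tau_Y$ identifies $[\{u^3\ne-27\}/\mu_3]$ with $[\HH/\Gamma_1(3)]$. So $u$ is holomorphic on $\HH$ and transforms by a cubic character.
\item The function $u\varpi$ is modular of weight one for $\Gamma_1(3)$.
\item After continuation along $u>0$, $\varpi^\circ$ is a non-zero constant times $(3\tau_Y+1-\xi^2)\varpi$.
\end{itemize}

By \eqref{eq:tau} we may take $\tau=3\tau_Y$. By \eqref{eq:f2}, $f_2=u^2$. Thus
\[
12\kappa=E_2(3\tau_Y)/\varpi^2-u^2,
\]
and the period $\varpi$ does not vanish on $\HH$. The function $E_2(3\tau_Y)$ is quasi-modular of weight two for $\Gamma_1(3)$. So (1) and (3) follow from Theorem~\ref{thm:A}(2).

From \eqref{eq:kappa}, \eqref{eq:eta} and the third fact,
\begin{equation}\label{eq:propagator}
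(\kappa^\circ-\kappa)\varpi^2=-\frac{\varpi^2}{\gamma_0}\,\partial_u\log\frac{\varpi^\circ}{\varpi}=\frac1{2\pi\iu\,(3\tau_Y+1-\xi^2)}.
\end{equation}
Hence $\kappa^\circ$ is holomorphic on $\HH$, which $\tau_\orb$ identifies with the disc of radius $r$. Together with Theorem~\ref{thm:CRC}, this gives (2).

Finally, form the graph sum in (4) with $\sum_i\delta_i\,\mathsf s_i\otimes\mathsf s_i$ on the edges, where the $\delta_i$ are variables. Differentiating in $\delta_i$ marks an edge. Cutting that edge shows that the graph sum satisfies the equations of Theorem~\ref{thm:A}(3), with $\partial/\partial\delta_i$ on the left. So does $\Omega^X|_{\kappa_i\to\kappa_i+\delta_i}$. The two agree at $\delta=0$, and hence to all orders in $\delta$. Setting $\delta_i=\kappa_i^\circ-\kappa_i$, and using Theorem~\ref{thm:CRC} and \eqref{eq:propagator}, gives (4).
\end{proof}

\end{document}
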